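\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BSU}{\mathrm{BSU}}
\newcommand{\slone}{\mathrm{sl}_1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\title{The Commutativity of the Quillen Idempotent\\ and of $p$-typical Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

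\begin{document}
\maketitle

\begin{abstract}
We prove that at every prime the Quillen idempotent of $\MU_{(p)}$ is an $\E_4$ map and is not an $\E_5$ map. We also find the sharp bound for arbitrary $p$-typical orientations: $p$-adic $K$-theory has one which is $\E_{2p}$, and no ring with nonzero $K(1)$-localization has one which is $\E_{2p+1}$. Both results come from a necessary and sufficient condition for a complex orientation of height one to be $\E_n$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Main Results}

Quillen \cite{Qui69} split the Brown--Peterson spectrum off $p$-local complex bordism by homotopy ring maps
\[\BP\xrightarrow{\ i\ }\MU_{(p)}\xrightarrow{\ r\ }\BP.\]
The idempotent $\varepsilon=ir$ replaces a formal group law by its $p$-typification. Since $\MU_{(p)}$ is an $\E_\infty$ ring, one can ask for the largest $n$ such that $\varepsilon$ is an $\E_n$ map. More generally, one can ask how commutative any $p$-typical orientation can be.

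Chadwick and Mandell \cite{CM15} proved that $\varepsilon$ is $\E_2$, and that some ring endomorphisms of $\MU$ are not $\E_4$. Basterra and Mandell \cite{BM13} made $\BP$ an $\E_4$ ring by an obstruction theory which does not identify the resulting splitting with Quillen's. In the other direction, Johnson and Noel \cite{JN10} obstructed $p$-typical $H_\infty$ orientations for $p\le 13$, and Lawson \cite{Law18} and Senger \cite{Sen24} showed that $\varepsilon$ is not $\E_{2p+3}$. Carmeli and Luecke \cite{CL25} then showed that $\varepsilon$ is not $\E_5$ for $p=2,3$. Our first theorem settles the question at all primes.

\begin{introthm}[\ref{thm:E4}, \ref{thm:notE5}]\label{A}
For every prime $p$, the Quillen idempotent is an $\E_4$ map and is not an $\E_5$ map.
\end{introthm}

\begin{cor}[\ref{cor:BP}]
There is an $\E_4$ structure on $\BP$ for which Quillen's maps $i$ and $r$ exhibit $\BP$ as a retract of $\MU_{(p)}$ in $\E_4$ rings.
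\end{cor}

For general $p$-typical orientations, Carmeli and Luecke proved that an $\E_\infty$ ring with nonzero $K(1)$-localization has none which is $\E_5$ if $p=2$, and none which is $\E_{2p+3}$ if $3\le p\le 13$. Sukarto \cite{Suk26} recently ruled out $p$-typical $H_\infty$ orientations of such rings at all primes, and observed that the $\E_\infty$ hypothesis in \cite{CL25} can be removed. For $p>13$, \cite[Corollary D]{Suk26} gives an obstruction at $n$ roughly $6p+2d$, where $d\geq 3$ is the $p$-adic valuation of $\binom{3p-1}{p-1}-\binom{2p-1}{p-1}$. We lower the bound at every odd prime, and show that the new bound is optimal.

\begin{introthm}[\ref{thm:obstruction}, \ref{thm:existence}]\label{B}
Let $p$ be any prime.
\begin{enumerate}
\item If an $\E_{2p+1}$ ring $R$ has a $p$-typical $\E_{2p+1}$ orientation, then $L_{K(1)}R=0$.
\item There is a $p$-typical $\E_{2p}$ orientation of $\mathrm{KU}^\wedge_p$.
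\end{enumerate}
\end{introthm}

The orientation in (2) is explicit. For odd $p$ its genus takes the value $1+p^{p-1}+p^{2p-1}+\dots+p^{ip-1}$ on $\CP^{p^i-1}$, and vanishes on the other projective spaces of positive dimension.

Both theorems rest on a classification at height one. Let $R$ be a $K(1)$-local $\E_\infty$ algebra over $\mathrm{KU}^\wedge_p$ with even, torsion-free homotopy. Then $\Lambda=\pi_0R$ has a Frobenius lift $\psi$, and an orientation of $R$ is given by a coordinate $f\in\Lambda[\![q-1]\!]$ on the multiplicative formal group. Define $Nf$ by $(Nf)(q^p)=\prod_{\zeta^p=1}f(\zeta q)$, and write $f^\psi$ for the result of applying $\psi$ to the coefficients of $f$.

\begin{introthm}[\ref{thm:criterion}]\label{C}
For $k\ge1$, the orientation with coordinate $f$ is $\E_{2k+1}$ if and only if it is $\E_{2k+2}$, if and only if
\[\log(Nf/f^\psi)\in\Lambda+p^{k+1}\Big(q\frac{d}{dq}\Big)^k\Lambda[\![q-1]\!].\]
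\end{introthm}

For $k=1$ this condition is a family of congruences on the values of the genus on projective spaces, and $p$-typification visibly preserves them. The Hattori--Stong theorem then carries the conclusion from $K$-theory back to $\MU$.

\begin{rem}
As $k\to\infty$, Theorem \ref{C} becomes a form of Ando's norm condition \cite{And95}, whose sufficiency for $\E_\infty$ orientations at height one is known (cf.\ \cite{AHR10,Bal23}). The operator $N$ is Coleman's \cite{Col79}; see \cite{Zha23} for its relation to Ando's work. Our use of Rezk's logarithm follows \cite{AHR10}, and our use of the spaces $B^n\BU$ follows \cite{CM15}. Restricting power operations to configuration spaces is the method of \cite{CL25}. Lagrange inversion and the $\delta$-ring of $K\otimes R$ also appear in \cite{Suk26}. The case $k=1$ was suggested to us in part by the integrality of dilogarithms studied by Schwarz, Vologodsky and Walcher \cite{SVW13}.
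\end{rem}

\subsection{Conventions}
An \emph{orientation} of $R$ is a homotopy ring map $\MU\to R$. We say that it \emph{is} $\E_n$ if it is homotopic to an $\E_n$ map. It is \emph{$p$-typical} if $\MU_*\to\pi_*R_{(p)}$ factors through $r_*$. We write $K=\mathrm{KU}^\wedge_p$. A \emph{flat $K$-algebra} is a $K(1)$-local $\E_\infty$ $K$-algebra $R$ with $\pi_1R=0$ and $\pi_0R$ torsion-free. The ring $\pi_0R$ is then $p$-complete and carries the Frobenius lift $\psi(a)=a^p+p\delta(a)$ of \cite{Hop14}. We write $\slone R$ for the connected cover of the spectrum of units, and use reduced cohomology when it is the coefficient spectrum. The coefficient of $y^n$ in $h$ is $[y^n]h$. Congruences between series with coefficients in $\Lambda[1/p]$ are modulo multiples of series with coefficients in $\Lambda$.

\section{$\E_n$ orientations at height one}
In this section we prove Theorem \ref{C}, and then derive a formula for the norm which makes it usable.

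\subsection{Coordinates on the multiplicative group}
Let $\Lambda$ be a torsion-free $p$-complete ring. Put
\[\cO=\Lambda[\![x]\!],\qquad q=1+x,\qquad z=\log q,\qquad D=q\frac{d}{dq}=\frac{d}{dz}.\]
Define operators on $\cO$ by
\[(Vh)(q)=h(q^p),\qquad (Th)(q^p)=\frac1p\sum_{\zeta^p=1}h(\zeta q),\qquad (Nh)(q^p)=\prod_{\zeta^p=1}h(\zeta q).\]
Then $TV=1$, $DV=pVD$ and $TD=pDT$. We have $\cO=\bigoplus_{a=0}^{p-1}q^aV\cO$, and $D(q^aVh)=q^aV(ah+pDh)$. Hence $D$ is bijective on $\ker T$, the sum of the summands with $a\neq0$. Modulo $p$ we get $D^{p-1}\equiv1-VT$ and $D^p\equiv D$.

\begin{lem}\label{lem:T}
We have $h\in D^k\cO$ if and only if $Th\in p^kD^k\cO$. Likewise $h\in\Lambda+D^k\cO$ if and only if $Th\in\Lambda+p^kD^k\cO$.
\end{lem}
\begin{proof}
Use $TD^k=p^kD^kT$ in one direction. In the other, write $h=(h-VTh)+VTh$, and use $\ker T\subset D^k\cO$ and $Vp^kD^k=D^kV$.
\end{proof}

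A \emph{coordinate} is an element $f\in x\cO^\times$. It is \emph{strict} if $f\equiv x$ modulo $x^2$. Its \emph{logarithm} is the series $L(y)=\sum l_ny^n$ with $L(f)=z$. Thus $Q=\exp L$ is the integral series with $Q(f)=q$. Writing $\theta=y\,d/dy$, we put
\[S=\theta L=\theta Q/Q=\sum s_ny^n\in y\Lambda[\![y]\!]^\times,\qquad s_n=nl_n.\]
If we identify $\Lambda[\![y]\!]$ with $\cO$ by $y=f$, then $D=S^{-1}\theta$. The coordinate is \emph{$p$-typical} if $l_n=0$ unless $n$ is a power of $p$.

When $\Lambda$ has a Frobenius lift $\psi$, we also put
\begin{equation}\label{eq:A}
A(y)=\sum a_ny^n=L(y)-\frac1pL^\psi(y^p)=\frac1p\log\frac{Q(y)^p}{Q^\psi(y^p)}\in y\Lambda[\![y]\!].
\end{equation}
Conversely, Dwork's lemma says that a series $L=y+\cdots$ for which $A$ is integral is the logarithm of a strict coordinate.

\subsection{The criterion}
Let $R$ be a flat $K$-algebra and $\Lambda=\pi_0R$. Then $R^0(\CP^\infty)=\cO$, with $q$ the tautological line bundle. Multiplying by the Bott class $\beta$ identifies orientations $\phi$ of $R$ with strict coordinates $f$, and Mishchenko's formula gives $\phi[\CP^{n-1}]=s_n\beta^{n-1}$. We normalize so that $f=x$ is the Todd orientation, which is $\E_\infty$ \cite{Joa04}.

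We use two results from the literature. The first is a consequence of the multiplicative Thom isomorphism.

\begin{prop}[{\cite[Section 1]{CM15}}]\label{prop:CM}
Let $R$ be an $\E_\infty$ ring with an $\E_\infty$ orientation $u$. Let $\phi$ be another orientation, and let $g\in(\slone R)^0(\CP^\infty)$ be the ratio of the coordinates of $\phi$ and $u$. Then $\phi$ is $\E_n$ if and only if $g$ lies in the image of
\[(\slone R)^n(B^n\BU)\longrightarrow(\slone R)^n(\Sigma^n\CP^\infty).\]
\end{prop}

The second is Rezk's logarithm \cite[Theorem 1.9]{Rez06}. For a flat $K$-algebra $R$, it is a map of spectra $\ell:\slone R\to R$ which acts on cohomology classes by $\ell(g)=\frac1p\log(g^p/\psi g)$. On $\CP^\infty$ we have $\psi g=Vg^\psi$. On $\pi_{2j}\cong\Lambda$ the map $\ell$ is $1-p^{j-1}\psi$.

\begin{thm}\label{thm:criterion}
Let $\phi$ be an orientation of a flat $K$-algebra $R$, with coordinate $f$, and let $k\ge1$. The following are equivalent.
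\begin{enumerate}
\item $\phi$ is $\E_{2k+1}$.
\item $\phi$ is $\E_{2k+2}$.
\item $\ell(f/x)\in\Lambda+D^k\cO$.
\item $\log(Nf/f^\psi)\in\Lambda+p^{k+1}D^k\cO$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $g=f/x$. Since $Nx=\pm x$, with the minus sign only for $p=2$, we have $pT\ell(g)=\log(Nf/f^\psi)$. So (3) and (4) are equivalent by Lemma \ref{lem:T}. Clearly (2) implies (1).

We next observe that $g$ extends over $B^n\BU$ if and only if $\ell(g)$ does. Let $C$ be the cofiber of $\Sigma^\infty\CP^\infty\to\Sigma^{-n}\Sigma^\infty B^n\BU$. It is $3$-connected by the Hurewicz theorem. As $1-p^{j-1}\psi$ is bijective for $j\geq2$, the fiber of $\ell$ has no homotopy above degree $2$. Hence $[\Sigma^{-1}C,\slone R]\to[\Sigma^{-1}C,R]$ is injective. These are the groups containing the two obstructions.

\emph{(3) implies (2).} By Bott periodicity $B^{2k+2}\BU=\BU\langle2k+4\rangle$, and the composite
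\[\Sigma^{2k+2}\CP^\infty\to\BU\langle2k+4\rangle\to\BU\]
classifies $\beta^{k+1}x$. Products vanish on a suspension, so there the exterior powers and Adams operations satisfy $m\lambda^m=(-1)^{m-1}\Psi^m$. Therefore
\[\gamma^n(\beta^{k+1}x)=\beta^{k+1}\sum_{m=1}^n(-1)^{m-1}\binom{n-1}{m-1}m^k(q^m-1)=\beta^{k+1}\big(D^kg_n-(D^kg_n)|_{x=0}\big),\]
where $g_n=q(1-q)^{n-1}$. Every $h\in\cO$ is a sum $\sum_{n\ge1}e_ng_n$ with $e_n\in\Lambda$, and $\sum e_n\gamma^n$ converges in $R^0(\BU)$. If $\ell(g)-D^kh$ is constant, this class gives the required extension of $\ell(g)$.

\emph{(1) implies (3).} Loop an extension of $\ell(g)$ over $B^{2k+1}\BU$. This gives a primitive class in $R^0(\BU\langle2k+2\rangle)$ whose restriction to $\Sigma^{2k}\CP^\infty$ is $\beta^k\ell(g)$. The map $\BU\langle2k+2\rangle\to\BSU$ is a $K(1)$-equivalence, because $K(\Z,j)$ is $K(1)$-acyclic for $j\geq3$ \cite{AH68}. So our class comes from a primitive class $\xi\in R^0(\BSU)$.

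The Chern character of $\xi$ is primitive, so it has the form $\sum_{n\ge2}e_n\,n!\,\mathrm{ch}_n$ with $e_n\in\Lambda[1/p]$. Put $h=\sum e_nz^n$. Evaluating $\xi$ on $\beta^kx$, and on $x_1x_2\in K^0(\CP^\infty\times\CP^\infty)$, gives
\[\ell(g)=D^kh-(D^kh)|_{x=0},\qquad h(z_1+z_2)-h(z_1)-h(z_2)\in\Lambda[\![x_1,x_2]\!].\]
The second series restricts to a $\mathbb G_a$-valued $2$-cocycle on each group scheme $\mu_{p^j}$ over $\Lambda$. Diagonalizable groups have no higher cohomology, so it is the coboundary of a unique element of $\Lambda[q]/(q^{p^j}-1)$. In the limit, it is the coboundary of some $\tilde h\in\cO$. Now $h-\tilde h$ is additive, so it is a multiple of $z$. Thus $\ell(g)-D^k\tilde h$ is constant.
\end{proof}

\subsection{A formula for the norm}
The following is a form of Lagrange inversion. Write $U(\sum c_ny^n)=\sum c_{pn}y^n$.

\begin{prop}\label{prop:lagrange}
Let $f,f_1$ be coordinates with logarithms $L,L_1$, and put $S=\theta L$, $S_1=\theta L_1$. Suppose that $pL(y)=L_1(y^p)+pA_1(y)$ with $A_1\in y\Lambda[\![y]\!]$. Then $Nf\equiv f_1$ modulo $p$, and
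\begin{align}
\log(Nf/f_1)&=\sum_{n\ge1}\frac{(-p)^n}{n!}D^{n-1}\Big(\frac{U(A_1^n)}{S_1}(f_1)\Big),\label{eq:norm}\\
T\Big(\frac{y^j}{S}(f)\Big)&=\sum_{n\ge0}\frac{(-p)^n}{n!}D^{n}\Big(\frac{U(y^jA_1^n)}{S_1}(f_1)\Big)\qquad(j\geq1).\label{eq:trace}
\end{align}
The sums converge $p$-adically in each coefficient of $x$.
\end{prop}
\begin{proof}
Let $\Lambda_t$ be the $p$-completion of $\Lambda[t]$, and put $\Gamma_t(y)=L_1(y^p)+ptA_1(y)$. Then $\exp\Gamma_t\in\Lambda_t[\![y]\!]$ is congruent to $\exp L_1(y^p)$ modulo $p$. By Weierstrass preparation over $\Lambda_t[\![x]\!]$, the series $\exp\Gamma_t(y)-q$ is a unit times a distinguished polynomial $P_t(y)$ of degree $p$. Let $\Pi_t$ be the product of the roots of $P_t$, and $\Sigma_{j,t}$ the sum of their $j$-th powers. We have $P_0=y^p-f_1$, while after replacing $q$ by $q^p$ the roots of $P_1$ are the $f(\zeta q)$. So
\[\Pi_0=(-1)^{p-1}f_1,\qquad\Pi_1=Nf,\qquad\Sigma_{j,0}=p\,U(y^j)(f_1),\qquad\Sigma_{j,1}=pT(f^j).\]
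Setting $y=0$ in the factorization shows that $\Pi_t$ is $x$ times a unit, and that $\Pi_t/\Pi_0\equiv1$ modulo $p$. Both $\log(\Pi_t/\Pi_0)$ and $\Sigma_{j,t}$ lie in $\Lambda_t[\![x]\!]$, so their expansions in $t$ converge coefficientwise at $t=1$. It remains to compute these expansions, which we may do formally.

We have $\Gamma_t-z=u_tP_t$ for a unit $u_t\in\Lambda[1/p][\![t,z,y]\!]$. Divide by the same equation at $t=0$, and take logarithms in $\Lambda[1/p](\!(y)\!)[\![t,z]\!]$:
\[-\sum_{n\ge1}\frac{(-pt)^n}{n}\frac{A_1^n}{(L_1(y^p)-z)^n}=\log\frac{u_t}{u_0}-\sum_{j\ge1}\frac{\Sigma_{j,t}-\Sigma_{j,0}}{j}\,y^{-j}.\]
The series $\log(u_t/u_0)$ has no negative powers of $y$, and its constant term is $-\log(\Pi_t/\Pi_0)$. Comparing coefficients of $y^{-j}$, we find that
\[\sum_{n\ge1}\frac{(-pt)^n}{n!}D^{n-1}\,[y^0]\frac{U(y^jA_1^n)}{L_1(y)-z}\]
equals $\log(\Pi_t/\Pi_0)$ for $j=0$, and $(\Sigma_{j,t}-\Sigma_{j,0})/j$ for $j\geq1$. For $H\in y\Lambda[\![y]\!]$, changing variables in the residue gives
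\[[y^0]\frac{H}{L_1-z}=\sum_{m\geq0}z^m\operatorname{Res}\frac{H}{S_1}\frac{dL_1}{L_1^{m+1}}=\frac{H}{S_1}(f_1).\]
This proves \eqref{eq:norm}; note that $\log(-1)=0$ when $p=2$. For \eqref{eq:trace}, apply $D$ and use $pDT(f^j)=T(Df^j)$.
\end{proof}

Suppose that $\Lambda$ has a Frobenius lift, and write $S'=S^\psi=\sum s'_ny^n$. By \eqref{eq:A} we may take $f_1=f^\psi$ and $A_1=A$. In the variable $y=f^\psi$, where $D=\theta/S'$, we obtain
\begin{equation}\label{eq:main}
\frac1p\log\frac{Nf}{f^\psi}=\sum_{n\ge1}(-1)^n\frac{p^{n-1}}{n!}D^{n-1}h_n,\qquad h_n=\frac{U(A^n)}{S'}.
\end{equation}

\section{The Quillen idempotent}
In this section we prove Theorem \ref{A}. Throughout, $\cR=L_{K(1)}(K\otimes\MU)$. This is a flat $K$-algebra with $\pi_0\cR=\Z[b_1,b_2,\dots]^\wedge_p$. The $\E_\infty$ map $\iota:\MU_{(p)}\to\cR$ has coordinate $x+b_1x^2+b_2x^3+\cdots$. Precomposing an orientation with $\varepsilon$ retains $l_n$, $s_n$ and $a_n$ when $n$ is a power of $p$, and replaces them by zero otherwise.

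\subsection{Congruences for $\E_4$ orientations}

\begin{prop}\label{prop:E4}
An orientation of a flat $K$-algebra is $\E_4$ if and only if there is $c\in\Lambda$ such that
\begin{equation}\label{eq:E4}
a_{pn}\equiv(c+n\kappa_n)\,s'_n\pmod{pn}\qquad\text{for all }n\ge1.
\end{equation}
Here $\kappa_n=0$ if $p$ is odd. If $p=2$, then $\kappa_n=a_2^2$ for odd $n$ and $\kappa_n=a_2^2+a_2^4$ for even $n$.
\end{prop}

Since $s_{pn}=s'_n+pn\,a_{pn}$, for odd $p$ this reads $s_{pn}\equiv(1+pnc)\psi(s_n)$ modulo $(pn)^2$.

\begin{proof}
The right side of \eqref{eq:main} is $-h_1+DH$, where
\[H=\sum_{n\ge2}(-1)^n\frac{p^{n-1}}{n!}D^{n-2}h_n\]
is taken modulo constants. This sum converges coefficientwise, because it does so after applying $\theta=S'D$. By Theorem \ref{thm:criterion}, the orientation is $\E_4$ if and only if for some $c\in\Lambda$
\begin{equation}\label{eq:E4series}
U(A)-cS'-\theta H\in p\,\theta\Lambda[\![y]\!].
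\end{equation}
Only $H$ modulo $p$ matters here. If $p$ is odd then $H\equiv0$, and \eqref{eq:E4series} is \eqref{eq:E4}.

Let $p=2$. We compute modulo $2$, and write $A'=A^\psi$. Applying $\theta$ to \eqref{eq:A} gives $\theta A'\equiv S'+S'^2$. As $\theta^2\equiv\theta$, also $\theta S'\equiv S'+S'^2$. In particular $S'^2$ is the even part of $S'$, and $D(1/S')\equiv(1+S')/S'^2$.

Let $w\in y(\Lambda/2)[\![y]\!]$ be the unique solution of $w+w^2=U(A)$. The odd and even parts of $A'$ are $S'+S'^2$ and $U(A)^2$. So $v=S'+w^2$ solves $v+v^2=A'$, that is, $v=\sum_{j\geq0}A'^{2^j}$. The number $2^{n-1}/n!$ is a unit exactly when $n$ is a power of $2$. Moreover $h_{2^j}\equiv A'^{2^{j-1}}/S'$ and $D^2\equiv D$. Thus, up to constants,
\begin{equation}\label{eq:H}
H\equiv h_2+\sum_{j\ge2}Dh_{2^j}\equiv\frac{v+v^2}{S'}+v^2\,\frac{1+S'}{S'^2}\equiv\frac{w^2}{S'}+\Big(\frac{w^2}{S'}\Big)^2.
\end{equation}

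We claim that each of \eqref{eq:E4series} and \eqref{eq:E4} implies $w=a_2S'$. By \eqref{eq:H} we have $\theta H\equiv w^2+w^2/S'$. So \eqref{eq:E4series} gives $e+e^2=c$ for $e=w/S'$. This forces $e$ to be constant, and $e(0)=a_2$. On the other hand, \eqref{eq:E4} at $n=1$ gives $c\equiv a_2+a_2^2$. The remaining congruences then give $U(A)\equiv a_2S'+a_2^2S'^2$, which proves the claim.

When $w=a_2S'$, formula \eqref{eq:H} becomes $H\equiv a_2^2S'+a_2^4S'^2\equiv\sum\kappa_ns'_ny^n$. Then \eqref{eq:E4series} and \eqref{eq:E4} are the same condition.
\end{proof}

\begin{cor}\label{cor:typify}
If $\phi$ is an $\E_4$ orientation of a flat $K$-algebra, then so is $\phi\varepsilon$.
\end{cor}
\begin{proof}
Use the same $c$. The congruence \eqref{eq:E4} is unchanged when $n$ is a power of $p$, and otherwise both sides become zero.
\end{proof}

\subsection{Descent from $K$-theory}
Recall that $H^*(\BU\langle6\rangle;\Z_{(p)})$ is a polynomial ring with one generator in each degree $2m+4$, $m\geq1$. Under $\Sigma^4\CP^\infty\to\BU\langle6\rangle$ this generator restricts to $d_m$ times a generator, with $d_m\neq0$. See \cite{Sin68} and \cite[Section 6]{CM15}.

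\begin{lem}\label{lem:descent}
Let $j:R\to R'$ be a map of $p$-local $\E_\infty$ rings with even, torsion-free homotopy. Suppose that $R$ has an $\E_\infty$ orientation, and that $\pi_{2m}R/p\to\pi_{2m}R'/p$ is injective for $m\geq1$. If $\phi$ is an orientation of $R$ and $j\phi$ is $\E_4$, then $\phi$ is $\E_4$.
\end{lem}
\begin{proof}
Put $Y=\BU\langle6\rangle$, and let $E$ be $\slone R$ or $\slone R'$. The Atiyah--Hirzebruch spectral sequences for $\CP^\infty$, $Y$ and $Y\wedge Y$ collapse. So $E^0(\CP^\infty)$ and $E^4(Y)$ are complete filtered groups, with $m$-th graded pieces $\pi_{2m}E$ and $H^{2m+4}(Y;\pi_{2m}E)$.

We claim that if $g\in E^0(\CP^\infty)$ has filtration at least $m$ and extends to $\xi\in E^4(Y)$, then $\xi$ can be chosen of filtration at least $m$. Suppose that $\xi$ has filtration $m'<m$. Its leading term restricts to zero. Since $d_{m'}\neq0$ and $\pi_{2m'}E$ is torsion-free, that term is decomposable. It is therefore the leading term of a class pulled back along the reduced diagonal $Y\to Y\wedge Y$. Such a class vanishes on the suspension $\Sigma^4\CP^\infty$, so we may subtract it from $\xi$. Repeating this proves the claim. In particular, the image of $g$ in $\pi_{2m}E$ is divisible by $d_m$.

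Now suppose that $g\in(\slone R)^0(\CP^\infty)$ has filtration at least $m$, and that $jg$ extends over $Y$. The image of $g$ in $\pi_{2m}R$ is divisible by $d_m$ in $\pi_{2m}R'$, hence in $\pi_{2m}R$ by our hypotheses. So there is $\xi_m\in(\slone R)^4(Y)$, of filtration at least $m$, whose restriction agrees with $g$ modulo filtration $m+1$. Subtract it and continue. The sum $\sum\xi_m$ converges to an extension of $g$, and Proposition \ref{prop:CM} finishes the proof.
\end{proof}

\begin{thm}\label{thm:E4}
The Quillen idempotent is $\E_4$ at every prime.
\end{thm}
\begin{proof}
The orientation $\iota\varepsilon$ of $\cR$ is $\E_4$ by Corollary \ref{cor:typify}. The Hattori--Stong theorem \cite{Hat66,Sto65} says that $\pi_*\MU\to\mathrm{KU}_*\MU$ is split injective. So Lemma \ref{lem:descent} applies to $\iota$.
\end{proof}

\begin{cor}\label{cor:BP}
There is an $\E_4$ structure on $\BP$ for which $i$ and $r$ lift to $\E_4$ maps with $ri\simeq\mathrm{id}$.
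\end{cor}
\begin{proof}
The telescope of an $\E_4$ lift of $\varepsilon$ is an $\E_4$ ring. It is equivalent to $\BP$ in a way that identifies the map from $\MU_{(p)}$ with $r$. Basterra and Mandell \cite{BM13} construct an $\E_4$ ring $\BP'$, with underlying spectrum $\BP$, and an $\E_4$ map $i':\BP'\to\MU_{(p)}$. The map $ri'$ is unital, and hence an equivalence. So $\varepsilon i'(ri')^{-1}$ is an $\E_4$ map homotopic to $i$. Its composite with $r$ is an $\E_4$ automorphism of $\BP$ whose underlying map is the identity. Precompose with the inverse of this automorphism.
\end{proof}

\subsection{The obstruction to an $\E_5$ structure}

\begin{thm}\label{thm:notE5}
The Quillen idempotent is not $\E_5$ at any prime.
\end{thm}
\begin{proof}
The case $p=2$ is in \cite{CL25}, and also follows from Theorem \ref{thm:obstruction} below. Let $p$ be odd. For an $\E_5$ orientation of a flat $K$-algebra, \eqref{eq:main} is constant modulo $p^2$ by Theorem \ref{thm:criterion}. The terms with $n\geq4$ are divisible by $p^2$. So for some $c\in\Lambda$,
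\[U(A)-\frac p2\,\theta\Big(h_2-\frac p3Dh_3\Big)\equiv cS'\pmod{p^2}.\]
The coefficients of $y^p$ and of $y$ give
\[a_{p^2}\equiv cs'_p,\qquad a_p-\frac p2\chi\equiv c\pmod{p^2},\qquad\text{where }\chi=[y]\Big(h_2-\frac p3Dh_3\Big).\]
Since $s_p=1+pa_p$ is a unit, $\chi$ modulo $p$ is determined by $a_p$ and $a_{p^2}$.

If $\varepsilon$ were $\E_5$, this would apply to both $\iota$ and $\iota\varepsilon$, giving $\chi(\iota)\equiv\chi(\iota\varepsilon)$ in $\F_p[b_1,b_2,\dots]$. Now
\[[y]h_2=[y^{2p}]A^2-s'_2\,[y^p]A^2.\]
The term involving $h_3$ vanishes modulo $p$ unless $p=3$. In that case $h_3\equiv A^\psi/S'$, so the term depends only on $a_2,a_3,s_2,s_3$. For the orientation $\iota$, the elements $a_n$ and $s_n$ with $n<2p$ are polynomials in $b_1,\dots,b_{n-1}$, and $a_{2p-1}=l_{2p-1}$ is $-b_{2p-2}$ plus a polynomial in the earlier $b_j$. Hence, modulo $p$,
\[\chi(\iota)\in-2b_{2p-2}+\F_p[b_1,\dots,b_{2p-3}],\qquad\chi(\iota\varepsilon)\in\F_p[b_1,\dots,b_{p-1}].\]
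These cannot agree.
\end{proof}

\section{The sharp bound for $p$-typical orientations}
In this section we prove Theorem \ref{B}. Both halves come from the leading term of the norm of a $p$-typical coordinate.

\subsection{Norms of $p$-typical coordinates}
Let $f$ be a strict $p$-typical coordinate over a torsion-free $p$-complete ring $\Lambda$. Write $m_i=s_{p^i}$, and put
\[L_j(y)=\sum_{i\geq0}m_{i+j}\frac{y^{p^i}}{p^i},\qquad S_j=\theta L_j.\]
Then $L_0=L$ and
\begin{equation}\label{eq:shift}
pL_j(y)=L_{j+1}(y^p)+pm_jy.
\end{equation}
By induction each $\exp L_j$ is integral, and $\exp L_{j+1}(y^p)\equiv(\exp L_j(y))^p$ modulo $p$. So $m_j\equiv1$ modulo $p$, and $L_j$ is the logarithm of a coordinate $f_j$. If $\Lambda=\Z_p$, then $f_j\equiv f$ modulo $p$.

For odd $p$ we will repeatedly use the estimates
\begin{equation}\label{eq:val}
v_p\Big(\frac{p^{pn}}{(pn)!}\Big)=v_p\Big(\frac{p^{n(p-1)}}{n!}\Big)\ge2p-2\geq p+1\quad(n\ge2),\qquad v_p\Big(\frac{p^n}{n!}\Big)\geq\min(n,p-1).
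\end{equation}
Applying \eqref{eq:norm} to \eqref{eq:shift} gives, for odd $p$,
\begin{equation}\label{eq:typnorm}
\log(Nf/f_1)\in-\frac{p^{p-1}}{(p-1)!}D^pf_1+p^{2p-2}D^{p}\cO.
\end{equation}

\begin{rem}\label{rem:todd}
For odd $p$, the $p$-typification of the Todd orientation has all $m_i=1$, so $f_1=f$. The series $D^pf\equiv Df=f/S(f)$ is not constant modulo $p$. By \eqref{eq:typnorm} and Theorem \ref{thm:criterion}, this orientation of $K$ is $\E_{2p-2}$ and is not $\E_{2p-1}$. At $p=3$ this recovers by hand the computer-assisted obstruction of \cite{CL25}. For $p\geq5$ it shows that the Todd orientation cannot detect Theorem \ref{thm:notE5}.
\end{rem}

The next result says that the norm of a $p$-typical coordinate is never $p$-typical modulo $p^{p+1}$.

\begin{prop}\label{prop:atypical}
Let $f$ be a strict $p$-typical coordinate, and let $L_N=\sum\lambda_ny^n$ be the logarithm of $Nf$. Then $p^p$ lies in the ideal of $\Lambda$ generated by $p^{p+1}$ and the $\lambda_n$ with $n>1$ prime to $p$.
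\end{prop}
\begin{proof}[Proof for odd $p$]
Put $y=f_1$ and $\eta=\log(Nf/f_1)\in p^{p-1}\cO$. Then $L_1(y)=L_N(ye^\eta)=\sum_n\eta^n\theta^nL_N/n!$, and $\theta L_N$ is integral. By \eqref{eq:val} and \eqref{eq:typnorm},
\[L_N\equiv L_1-\eta S_1\equiv L_1+\frac{p^{p-1}}{(p-1)!}S_1D^py\pmod{p^{p+1}}.\]
The integers $n=1+j(p-1)$ with $2\le j\le p-1$ are prime to $p$. It suffices to show that for one of them $[y^n]S_1D^py$ is $p$ times a unit.

The terms of $L_1$ of degree at least $p^2$ affect $S_1D^py$ only in degrees at least $p^2-p+1$, which exceeds all these $n$. After scaling by the unit $m_1$, we may therefore replace $L_1$ by $y+vy^p/p$, where $v=m_2/m_1$ is a unit. Put
\[\sigma=vy^{p-1},\qquad\tau=\frac{\sigma}{1+\sigma},\qquad\mu(e)=\frac{(1+e)^p-1}{pe}-1.\]
Then $S_1=y(1+\sigma)$ and $L_1(y+ye)-L_1(y)=ye(1+\sigma)(1+\tau\mu)$. Lagrange's formula for the $p$-th derivative of an inverse function gives
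\[D^py=(p-1)!\,y^{1-p}(1+\sigma)^{-p}\,[e^{p-1}](1+\tau\mu)^{-p}.\]
Since $[e^{p-1}]\mu=1/p$, we get $S_1D^py=-(p-1)!\,vy\,\Omega$, where
\[\Omega=(1-\tau)^p\Big(1-\sum_{m=2}^{p-1}\binom{-p}{m}\tau^{m-1}[e^{p-1}]\mu^m\Big).\]
The numbers $[e^{p-1}]\mu^m$ with $m\geq2$ lie in $\Z_{(p)}$, and the last of them is $(\frac{p-1}2)^{p-1}\equiv1$ modulo $p$. Also $\binom{-p}{m}\equiv(-1)^mp/m$ modulo $p^2$. Thus
\[\Omega\equiv1+p\Big(G(\tau)-\sum_{j=1}^{p-1}\frac{\tau^j}j\Big)\pmod{p^2,\tau^p},\]
where $G\in\tau\F_p[\tau]$ is monic of degree $p-2$. The coefficients of $\tau^{p-2}$ and $\tau^{p-1}$ in $\Omega$ are therefore $3p/2$ and $p$ modulo $p^2$, and these differ.

Regard $\Omega$ as an element of $\Z_{(p)}[\![\sigma]\!]$. The coefficients of $\sigma,\dots,\sigma^{p-1}$ are divisible by $p$. If those of $\sigma^2,\dots,\sigma^{p-1}$ were all divisible by $p^2$, we would have
\[\Omega\equiv1+b\sigma=1+b(\tau+\tau^2+\cdots)\pmod{p^2,\tau^p}\]
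for some $b$, a contradiction.
\end{proof}

\begin{proof}[Proof for $p=2$]
Put $y=f(q)$, $y'=f(-q)$ and $w=yy'=(Nf)(q^2)$. Then $L(y)=L(y')=z$, so $L_N(w)=L(y)+L(y')$. Rescaling $f$ and $z$ by the unit $m_1$ multiplies each $\lambda_n$ by a unit, so we may assume $m_1=1$. Let $u_i=(y^{2^i}+y'^{2^i})/2\in\Lambda[\![w]\!]$ and $u=u_0$. Then $u_{i+1}=2u_i^2-w^{2^i}$. Expanding $L(y)+L(y')$ and $(L(y)-L(y'))/(y-y')$ gives
\[L_N(w)=\sum_{i\ge0}2^{1-i}m_iu_i,\qquad\sum_{i\geq0}m_iu_0u_1\cdots u_{i-1}=0.\]
We have $u_1=2u^2-w$ and $u_2=w^2+8(u^4-u^2w)$. By induction, $u_i\equiv w^{2^{i-1}}$ modulo $2^{2i-1}$ for $i\geq2$. Hence, in odd degrees at least $3$, the series $L_N$ agrees modulo $8$ with $2(u+u^2+2u^2w)$.

Put $M=m_2+m_3w^2+m_4w^6+\cdots$, an even series, and $E=1-wM$. Modulo $4$ the second relation reads $1+u(E+2u^2M)\equiv0$. So
\[u^2\equiv E^{-2},\qquad u\equiv-E^{-1}+2ME^{-4}\pmod 4.\]
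The series $2ME^{-4}$ is even modulo $4$. In odd degrees, $u+u^2+2u^2w$ thus agrees modulo $4$ with
\[wME^{-2}+2wE^{-2}=\sum_{n\geq1}n(wM)^n+2wE^{-2}.\]
Using $E^{-2}\equiv1+w^2+w^4$ modulo $(2,w^6)$ and $m_2^2\equiv1$ modulo $4$, we find
\[\lambda_3\equiv2(m_3+3m_2+2),\qquad\lambda_5\equiv2(m_3+m_2+2)\pmod8.\]
Therefore $\lambda_3-\lambda_5\equiv4$ modulo $8$.
\end{proof}

The coefficients $\lambda_3$ and $\lambda_5$ correspond to the classes $MC_2$ and $MC_4$ of \cite{JN10}, which are the ones used in \cite{CL25}.

\subsection{The obstruction}
We need to know how much of the operation $\delta$ is preserved by an $\E_n$ map.

\begin{lem}\label{lem:delta}
Let $R$ be a flat $K$-algebra and $j:R\to R'$ a map of $\E_{2m+1}$ rings, $m\geq1$. If $a\in\pi_0R$ and $j(a)=0$, then $j(\delta a)\in p^m\pi_0R'$.
\end{lem}
\begin{proof}
Let $\rho$ be the permutation representation of $\Sigma_p$. The group $\tilde K^0(B\Sigma_p)$ is free over $\Z_p$ on $p-\rho$, and the total power of $a$ is $a^p+\delta(a)(p-\rho)\in R^0(B\Sigma_p)$ (cf.\ \cite{Hop14}).

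Let $B=\mathrm{Conf}_p(\mathbb R^{2m+1})/\Sigma_p$. By Cohen's calculation \cite[Part III]{CLM76}, $H_*(B;\F_p)$ maps isomorphically to $H_*(B\Sigma_p;\F_p)$ in degrees at most $2m(p-1)$, and vanishes in higher degrees. So the reduced $p$-local cohomology of $B$ consists of $m$ copies of $\Z/p$, in even degrees, all coming from $B\Sigma_p$. Thus $\tilde K^1(B)=0$, and $\tilde K^0(B)\cong\Z/p^m$ is generated by $p-\rho$. The $K$-module of pointed maps from the finite complex $B$ to $K$ is therefore $K/p^m$. It follows that multiplication by $p-\rho$ embeds $(\pi_0R')/p^m$ in $\tilde R'^0(B)$.

The map $j$ commutes with total powers over $B$, and the total power of $0$ is $0$. Hence $j(\delta a)(p-\rho)=0$ in $\tilde R'^0(B)$.
\end{proof}

\begin{thm}\label{thm:obstruction}
If an $\E_{2p+1}$ ring $R$ has a $p$-typical $\E_{2p+1}$ orientation, then $L_{K(1)}R=0$.
\end{thm}
\begin{proof}
The orientation induces an $\E_{2p+1}$ map $j:\cR\to R'=L_{K(1)}(K\otimes R)$, and it suffices to show that $R'=0$. Let $\Lambda=\pi_0\cR$, and let $f$ be the coordinate of $\iota$. Let $I\subset\Lambda$ be the ideal generated by the image of $\ker r_*$, moved to degree zero by powers of $\beta$. By hypothesis $j(I)=0$.

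Since $\iota$ is $\E_\infty$, Theorem \ref{thm:criterion} gives $Nf=Cf^\psi$ for some $C\in\Lambda^\times$. So the logarithm of $Nf$ has coefficients $\lambda_n=C^{-n}\psi(l_n)$. If $n>1$ is prime to $p$, then $l_n=s_n/n$ lies in $I$, and $\psi(l_n)=l_n^p+p\delta(l_n)$. By Lemma \ref{lem:delta},
\[j(\lambda_n)\in p^{p+1}\pi_0R'.\]

The $p$-completion of $\Lambda/I$ is $(\mathrm{KU}_0\BP)^\wedge_p$. This ring is torsion-free, and $f$ is $p$-typical over it. By Proposition \ref{prop:atypical}, $p^p$ lies in the ideal of $\Lambda$ generated by $I$, $p^{p+1}$ and these $\lambda_n$. Hence $p^p\in p^{p+1}\pi_0R'$. As $R'$ is $p$-complete, $p$ lies in the Jacobson radical of $\pi_0R'$, and so $p^p=0$ in $\pi_0R'$.

Finally, suppose that $p^e=0$ in $\pi_0R'$, with $1\le e\le p$. The element $\delta(p^e)=p^{e-1}-p^{pe-1}$ is a unit multiple of $p^{e-1}$. By Lemma \ref{lem:delta} its image lies in $p^p\pi_0R'=0$. Descending induction gives $1=0$ in $\pi_0R'$.
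\end{proof}

\begin{rem}
In particular, Quillen's map $r$ is not $\E_{2p+1}$ for any $\E_{2p+1}$ structure on $\BP$. The $\E_{2p+3}$ obstruction of Lawson and Senger applies to every map $\MU\to\BP$, and in that respect it is more general.
\end{rem}

\subsection{A $p$-typical $\E_{2p}$ orientation}
In this subsection $\Lambda=\Z_p$. The ring $\cO$ is compact, so the subgroups $p^aD^k\cO$ are closed. Suppose for now that $p$ is odd and that $f$ is a strict $p$-typical coordinate. Write $\langle n\rangle_j=(y^n/S_j)(f_j)$, so that $\langle1\rangle_j=Df_j$. By \eqref{eq:trace} and \eqref{eq:shift},
\begin{equation}\label{eq:typtrace}
T\langle n\rangle_j=\sum_{t\ge0,\ p\mid n+t}\frac{(-pm_j)^t}{t!}D^t\Big\langle\frac{n+t}p\Big\rangle_{j+1}.
\end{equation}

\begin{lem}\label{lem:weights}
Suppose that $1\le k\le p-1$ and $p\mid n+k$. Then $p^{ik}\langle p^in\rangle_j\in D^k\cO$ for all $i,j\geq0$.
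\end{lem}
\begin{proof}
By Lemma \ref{lem:T}, we must show that $T$ carries this element into $p^kD^k\cO$. By \eqref{eq:val}, every term of \eqref{eq:typtrace} with $t\geq k$ lies in $p^kD^k\cO$. If $i=0$ there are no other terms. If $i>0$ the only other term has $t=0$. It contributes $p^k\cdot p^{(i-1)k}\langle p^{i-1}n\rangle_{j+1}$, so we conclude by induction on $i$.
\end{proof}

The following identity supplies the correction which cancels the leading term of \eqref{eq:typnorm}.

\begin{lem}\label{lem:cancel}
Put $W=D^{p-1}\cO$. Then $\sum_{i\ge0}p^{i(p-1)}\langle p^i\rangle_0-D^pf\in pW$.
\end{lem}
\begin{proof}
Put $w_{i,j}=p^{i(p-1)}\langle p^i\rangle_j$ and $X_j=\sum_{i\geq0}w_{i,j}-D^pf$. These lie in $W$ by Lemma \ref{lem:weights}. The operator $T'=p^{1-p}T$ satisfies $T'D^{p-1}=D^{p-1}T$, so it preserves $W$ and $pW$. From \eqref{eq:typtrace} and \eqref{eq:val} we get, modulo $pW$,
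\[T'w_{i,j}\equiv w_{i-1,j+1}\quad(i\geq1),\qquad T'w_{0,j}\equiv\frac{m_j^{p-1}}{(p-1)!}D^pf_{j+1}\equiv-D^pf,\qquad T'D^pf=pD^pTf\equiv0.\]
In the middle congruence, the terms with $t=np-1$ and $n\geq2$ drop out because $p^t/t!=n\,p^{np}/(np)!$. Hence $T'X_j\equiv X_{j+1}$ modulo $pW$.

Modulo $p\cO$ we have $X_j\equiv Df_j-D^pf\equiv0$. So $T'^jX_0\in p\cO$ for all $j$. Writing $X_0=D^{p-1}G$, this says that $(1-VT)T^jG\equiv0$ modulo $p$ for all $j$. Thus $G\equiv V^jT^jG$ lies in $\F_p[\![x^{p^j}]\!]$ for every $j$. Therefore $G$ is constant modulo $p$, and $X_0\in pW$.
\end{proof}

\begin{thm}\label{thm:existence}
For every prime $p$, the ring $K$ has a $p$-typical $\E_{2p}$ orientation. For $p=2$ one may take the $2$-typification of the Todd orientation. For odd $p$ one may take the orientation with logarithm
\[L(y)=\sum_{i\geq0}\Big(1+\sum_{j=1}^ip^{jp-1}\Big)\frac{y^{p^i}}{p^i}.\]
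\end{thm}
\begin{proof}
The case $p=2$ is Corollary \ref{cor:typify}. For odd $p$ we have
\[A(y)=y+p^{p-2}B(y^p),\qquad B(y)=\sum_{i\ge0}p^{i(p-1)}y^{p^i}.\]
This is integral, so $L$ is the logarithm of a strict $p$-typical coordinate $f$. By Theorem \ref{thm:criterion} with $k=p-1$, it suffices to show that $\log(Nf/f)\in p^pW$.

Expanding $U(A^n)$ by the binomial theorem in \eqref{eq:main}, with $y=f$, gives
\[\log(Nf/f)=\sum_{(m,n)\neq(0,0)}(-1)^{m+n}\,\frac{p^{m(p-1)}}{m!}\,\frac{p^{pn}}{(pn)!}\,D^{m+pn-1}\Big(\frac{y^nB^m}{S}\Big).\]
The terms $(1,0)$ and $(0,1)$ add up to $-p^{p-1}(B/S-D^pf)$ modulo $p^pW$. This lies in $p^pW$ by Lemma \ref{lem:cancel}.

In every other term the scalar is divisible by $p^{2p-2}$, by \eqref{eq:val}. So it is enough to show that $D^{m+pn-1}(y^nB^m/S)\in W$. This is clear if $m+pn\geq p$. Otherwise $n=0$ and $2\leq m\le p-1$, and $B^m/S$ is a sum of terms
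\[p^{(p-1)(i_1+\dots+i_m)}\langle p^{i_1}+\dots+p^{i_m}\rangle_0.\]
Let $i$ be the smallest of $i_1,\dots,i_m$, and suppose that it occurs $a$ times. Then $p^{i_1}+\dots+p^{i_m}=p^in'$ with $n'\equiv a$ modulo $p$. By Lemma \ref{lem:weights} the term lies in $D^{p-a}\cO$. Since $a\le m$, applying $D^{m-1}$ carries it into $W$.
\end{proof}

\begin{ques}
What is the largest $n$ for which $\MU_{(p)}$ has some $p$-typical $\E_n$ orientation, not necessarily Quillen's? Theorems \ref{A} and \ref{B} give $4\le n\le2p$, which answers the question at $p=2$. For odd $p$ our descent argument does not decide it, since it depends on the evenness of the cohomology of $\BU\langle6\rangle$.
\end{ques}

\begin{thebibliography}{SVW13}

\bibitem[AH68]{AH68} D.~W. Anderson and L. Hodgkin. The $K$-theory of Eilenberg--MacLane complexes. \emph{Topology}, 7:317--329, 1968.

\bibitem[AHR10]{AHR10} M. Ando, M.~J. Hopkins, and C. Rezk. Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms. Preprint, 2010.

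\bibitem[And95]{And95} M. Ando. Isogenies of formal group laws and power operations in the cohomology theories $E_n$. \emph{Duke Math. J.}, 79(2):423--485, 1995.

\bibitem[Bal23]{Bal23} W. Balderrama. Algebraic theories of power operations. \emph{J. Topol.}, 16(4):1543--1640, 2023.

\bibitem[BM13]{BM13} M. Basterra and M.~A. Mandell. The multiplication on BP. \emph{J. Topol.}, 6(2):285--310, 2013.

\bibitem[CL25]{CL25} S. Carmeli and K. Luecke. Tate-valued characteristic classes II: Applications. arXiv preprint, 2025.

\bibitem[CLM76]{CLM76} F.~R. Cohen, T.~J. Lada, and J.~P. May. \emph{The homology of iterated loop spaces}. Lecture Notes in Mathematics 533. Springer, 1976.

\bibitem[CM15]{CM15} S.~G. Chadwick and M.~A. Mandell. $E_n$ genera. \emph{Geom. Topol.}, 19(6):3193--3232, 2015.

\bibitem[Col79]{Col79} R.~F. Coleman. Division values in local fields. \emph{Invent. Math.}, 53:91--116, 1979.

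\bibitem[Hat66]{Hat66} A. Hattori. Integral characteristic numbers for weakly almost complex manifolds. \emph{Topology}, 5:259--280, 1966.

\bibitem[Hop14]{Hop14} M.~J. Hopkins. $K(1)$-local $E_\infty$-ring spectra. In \emph{Topological modular forms}, Math. Surveys Monogr. 201. Amer. Math. Soc., 2014.

\bibitem[JN10]{JN10} N. Johnson and J. Noel. For complex orientations preserving power operations, $p$-typicality is atypical. \emph{Topology Appl.}, 157(14):2271--2288, 2010.

\bibitem[Joa04]{Joa04} M. Joachim. Higher coherences for equivariant $K$-theory. In \emph{Structured ring spectra}, London Math. Soc. Lecture Note Ser. 315, pages 87--114. Cambridge Univ. Press, 2004.

\bibitem[Law18]{Law18} T. Lawson. Secondary power operations and the Brown--Peterson spectrum at the prime 2. \emph{Ann. of Math. (2)}, 188(2):513--576, 2018.

\bibitem[Qui69]{Qui69} D. Quillen. On the formal group laws of unoriented and complex cobordism theory. \emph{Bull. Amer. Math. Soc.}, 75:1293--1298, 1969.

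\bibitem[Rez06]{Rez06} C. Rezk. The units of a ring spectrum and a logarithmic cohomology operation. \emph{J. Amer. Math. Soc.}, 19(4):969--1014, 2006.

\bibitem[Sen24]{Sen24} A. Senger. The Brown--Peterson spectrum is not $\E_{2(p^2+2)}$ at odd primes. \emph{Adv. Math.}, 458:109996, 2024.

\bibitem[Sin68]{Sin68} W.~M. Singer. Connective fiberings over BU and U. \emph{Topology}, 7:271--303, 1968.

\bibitem[Sto65]{Sto65} R.~E. Stong. Relations among characteristic numbers I. \emph{Topology}, 4:267--281, 1965.

\bibitem[Suk26]{Suk26} E. Sukarto. Highly structured complex orientations are atypically $p$-typical. arXiv:2612.10553, 2026.

\bibitem[SVW13]{SVW13} A. Schwarz, V. Vologodsky, and J. Walcher. Framing the di-logarithm (over $\Z$). arXiv:1306.4298, 2013.

\bibitem[Zha23]{Zha23} H. Zhao. A proof for Ando's theorem on norm-coherent coordinates via the Coleman norm operator. arXiv:2310.09837, 2023.

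\end{thebibliography}

\end{document}
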